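\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\CR}{cr}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}{Question}
\newtheorem*{repstable}{Theorem \ref{thm:stable}}
\newtheorem*{repall}{Theorem \ref{thm:all}}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The conjugacy ratio by elementary counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ciobanu, Cox and Martino conjectured that a finitely generated group has positive conjugacy ratio exactly when it is virtually abelian. By four separate arguments they proved this for residually finite groups of stable subexponential growth, for hyperbolic groups and, with the standard generators, for right-angled Artin groups and the lamplighter group. We replace these arguments with two short counting inequalities. The first gives the subexponential theorem without residual finiteness. The two together prove the conjecture for every finitely generated group and every finite generating set.
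\end{abstract}
\maketitle

\section{Introduction}

In this paper we give a short, elementary proof that the conjugacy ratio detects virtually abelian groups. Let $G$ be a group with a finite generating set $X$. Write $\B(n)$ for the set of elements of word length at most $n$, and $C(n)$ for the set of conjugacy classes that meet $\B(n)$. The \emph{conjugacy ratio} \cite{Cox18,CCM19} is
\[
\CR_X(G)=\limsup_{n\to\infty}\frac{|C(n)|}{|\B(n)|}.
\]

For a finite group this number is the degree of commutativity, that is, the proportion of pairs of elements that commute. Antol\'in, Martino and Ventura \cite{AMV17} extended the degree of commutativity to finitely generated groups, and their work prompted the following conjecture of Ciobanu, Cox and Martino.

\begin{conj}[{\cite[Conjecture 1.1]{CCM19}}]\label{conj}
For any group $G$ with finite generating set $X$, the ratio $\CR_X(G)$ is positive exactly when $G$ is virtually abelian.
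\end{conj}

One says that $G$ has \emph{stable subexponential growth} with respect to $X$ if $|\B(n+1)|/|\B(n)|\to1$. The main theorem of \cite{CCM19}, Theorem 3.7 there, proves the conjecture for residually finite groups with this property. Its proof, which follows \cite{AMV17}, passes to a tower of finite quotients and uses the equidistribution of cosets in balls \cite{BV02} and the inequalities of Gallagher \cite{Gal70} and Gustafson \cite{Gus73}. Tointon \cite{Toi20} removed residual finiteness, working more generally with two-sided F{\o}lner sequences. He shows that cosets equidistribute uniformly over all subgroups, proves a version of a theorem of P.~M.~Neumann \cite{Neu89} for the degree of commutativity, and identifies the degree of commutativity with the conjugacy ratio.

In Section \ref{sec:stable} we obtain the theorem, in this stronger form, from a single inequality: if $G$ is not virtually abelian, then
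\begin{equation}\label{eq:first}
|C(n)|\le \frac2k\,|\B(n+2k)|\qquad\text{for all } n\ge0,\ k\ge1 .
\end{equation}

\begin{repstable}
Conjecture \ref{conj} holds whenever $G$ has stable subexponential growth with respect to $X$.
\end{repstable}

The ideas behind (\ref{eq:first}) come from Neumann and Tointon. We separate small classes from large ones as in \cite{Neu89}, and we intersect centralisers of bounded index as in \cite[Section 2]{Toi20}. The simplification is to apply these ideas directly to the classes in a ball, so that neither the degree of commutativity nor an equidistribution theorem is needed.

Groups of exponential growth have so far been treated family by family. The proof for hyperbolic groups in \cite{CCM19} rests on the growth estimates of Coornaert \cite{Coo93} and of Antol\'in and Ciobanu \cite{AC17}. The proofs there for the lamplighter group and for right-angled Artin groups use growth series and normal forms, and apply to the standard generators. Guo \cite{Guo25} later dealt with abelian-by-cyclic groups, for a particular type of generating set.

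Since (\ref{eq:first}) assumes nothing about growth, all that remains in general is to control the classes whose shortest elements lie near the boundary of the ball. Let $S(n)$ be the sphere of radius $n$, and $C^s(n)$ the set of classes whose shortest elements have length $n$. In Section \ref{sec:all} a double count shows that, in every finitely generated group and for each fixed $r\ge 1$,
\begin{equation}\label{eq:second}
|C^s(n)|\le (1+o(1))\,|S(n-r)|\qquad\text{as } n\to\infty .
\end{equation}
Inequalities (\ref{eq:first}) and (\ref{eq:second}) give the whole conjecture.

\begin{repall}
Let $G$ be any group with a finite generating set $X$. Then $\CR_X(G)>0$ if $G$ is virtually abelian, and $\CR_X(G)=0$ otherwise.
\end{repall}

This contains Theorems 3.7, 4.1, 4.3 and 4.12 of \cite{CCM19}. To our knowledge, (\ref{eq:second}) and the general case of Theorem \ref{thm:all} are new. The proofs use none of the results cited above.

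\section{Preliminaries}

Throughout, $G$ is generated by the finite set $X$. Adding inverses to $X$ does not change the word metric, so we assume that $X=X^{-1}$. We need two standard facts; for the first, compare \cite[Lemma 4.1]{Toi20}.

\begin{lem}\label{lem:orbit}
Let $G$ act on a set, and let $\omega$ be a point whose orbit has at least $k$ elements. Then $|\B(k)\,\omega|\ge k$.
\end{lem}

\begin{proof}
If $\B(j)\,\omega=\B(j+1)\,\omega$, then this set is $X$-invariant, and so is the whole orbit. Hence the sets $\B(j)\,\omega$ increase strictly until they fill the orbit.
\end{proof}

\begin{lem}\label{lem:index}
For each $k\ge1$, the intersection of all subgroups of $G$ of index at most $k$ has finite index.
\end{lem}

\begin{proof}
Each such subgroup is a point stabiliser for some homomorphism $G\to\Sym(k)$. There are only finitely many of these homomorphisms, since $X$ is finite.
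\end{proof}

\section{Groups of stable subexponential growth}\label{sec:stable}

The two propositions of this section make no assumption on growth. We begin with the easy direction, which is a variant of \cite[Proposition 3.4]{CCM19}.

\begin{prop}\label{prop:positive}
If $G$ is virtually abelian, then $\CR_X(G)>0$.
\end{prop}

\begin{proof}
Let $A$ be an abelian subgroup of finite index $m$, and choose $d$ so that $\B(d)$ contains a left transversal $T$ of $A$. For $n\ge d$ we have $\B(n-d)\subseteq T\,(A\cap\B(n))$. A conjugacy class meeting $A$ has at most $m$ elements, because $A$ centralises each of its own elements. Therefore
\[
\frac{|\B(n)|}{|\B(d)|}\le|\B(n-d)|\le m\,|A\cap\B(n)|\le m^2\,|C(n)|.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:first}
If $G$ is not virtually abelian, then $|C(n)|\le\frac2k|\B(n+2k)|$ for all $n\ge0$ and $k\ge1$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:orbit}, applied to conjugation, a class in $C(n)$ with more than $k$ elements has at least $k$ elements in $\B(n+2k)$. So there are at most $\frac1k|\B(n+2k)|$ such classes.

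Let $K$ be the intersection of the subgroups of index at most $k$, and let $A$ be the centraliser of $K$ in $G$. The centraliser of an element with at most $k$ conjugates contains $K$, so all the remaining classes lie in $A$. Now $A\cap K$ is abelian, and $K$ has finite index by Lemma \ref{lem:index}, so $A$ has infinite index. By Lemma \ref{lem:orbit}, applied to $G/A$, there are $t_1,\dots,t_k\in\B(k)$ in distinct left cosets of $A$. The sets $t_i(A\cap\B(n))$ are disjoint subsets of $\B(n+k)$. Hence the number of remaining classes in $C(n)$ is at most $|A\cap\B(n)|\le\frac1k|\B(n+k)|$.
\end{proof}

\begin{thm}\label{thm:stable}
Conjecture \ref{conj} holds whenever $G$ has stable subexponential growth with respect to $X$.
\end{thm}

\begin{proof}
For each fixed $k$ we have $|\B(n+2k)|/|\B(n)|\to1$. If $G$ is not virtually abelian, Proposition \ref{prop:first} therefore gives $\CR_X(G)\le 2/k$ for every $k$. The other direction is Proposition \ref{prop:positive}.
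\end{proof}

\section{Arbitrary finitely generated groups}\label{sec:all}

\subsection{Conjugacy classes of a given length}

To prove (\ref{eq:second}) we take a shortest word for a conjugacy class, permute it cyclically so that a chosen subword of length $r$ comes last, and delete that subword. Different classes may produce the same element of $S(n-r)$. We compensate by weighting each subword according to how often it can occur.

\begin{defn}
Let $P$ be a non-empty subset of $G$. A word over $X$ is \emph{minimal for $P$} if it is a shortest word representing an element of $P$. For a non-empty word $u$, let $\nu_u(P)$ be the largest number of pairwise disjoint occurrences of $u$, as a block of consecutive letters, in any one word that is minimal for $P$.
\end{defn}

The set $P$ will be either a conjugacy class or a single element $g$, in which case the minimal words are the geodesics for $g$. Note that the word attaining $\nu_u(P)$ is allowed to depend on $u$.

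\begin{prop}\label{prop:second}
For all $r\ge1$ and $n\ge 2r$,
\[
|C^s(n)|\le\left(1+\frac{|X|^r}{\lfloor n/r\rfloor-1}\right)|S(n-r)|.
\]
\end{prop}

\begin{proof}
Let $U$ be the set of all $|X|^r$ words of length $r$, and put $\nu(P)=\sum_{u\in U}\nu_u(P)$. If the minimal words for $P$ have length $\ell$, then cutting one of them into blocks of length $r$ shows that
\begin{equation}\label{eq:blocks}
\nu(P)\ge\lfloor \ell/r\rfloor .
\end{equation}

Consider a pair $(\kappa,u)\in C^s(n)\times U$ with $\nu_u(\kappa)>0$. Choose a minimal word for $\kappa$ with $\nu_u(\kappa)$ disjoint occurrences of $u$, and write it as $aub$, where the displayed $u$ is one of these occurrences. The cyclic permutation $bau$ is also minimal for $\kappa$. Hence $ba$ is a geodesic for an element $g=g(\kappa,u)\in S(n-r)$, and $gu\in\kappa$. We observe three things.
\begin{enumerate}[(i)]
\item The map $(\kappa,u)\mapsto(g,u)$ is injective, since $\kappa$ is the class of $gu$.
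\item $\nu_u(\kappa)\le\nu_u(g)+1$, since each of the other chosen occurrences of $u$ lies in $a$ or in $b$.
\item $\nu(\kappa)\ge\nu(g)$. Indeed, if $w$ is any geodesic for $g$, then $wu$ has length $n$ and represents an element of $\kappa$, so it is minimal for $\kappa$. Thus $\nu_v(\kappa)\ge\nu_v(g)$ for every $v\in U$.
\end{enumerate}
Summing over all such pairs, we obtain
\[
|C^s(n)|=\sum_{(\kappa,u)}\frac{\nu_u(\kappa)}{\nu(\kappa)}
\le\sum_{g\in S(n-r)}\ \sum_{u\in U}\frac{\nu_u(g)+1}{\nu(g)}
=\sum_{g\in S(n-r)}\left(1+\frac{|X|^r}{\nu(g)}\right).
\]
By (\ref{eq:blocks}), every denominator here is at least $\lfloor n/r\rfloor-1\ge1$, and the result follows.
\end{proof}

\begin{rem}
The model for this double count is the multiset version of Sperner's shadow inequality \cite{Spe28}, also called the local LYM inequality. Weighting by numbers of occurrences of a pattern is also familiar from Kesten's work on self-avoiding walks \cite{Kes63}. Cyclic permutations are used in \cite{AC17,CCM19,Guo25} to produce many distinct short elements in one class. We never need them to be distinct, which is why no information about the geodesics of $G$ is required.
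\end{rem}

\subsection{Proof of the conjecture}

\begin{thm}\label{thm:all}
Let $G$ be any group with a finite generating set $X$. Then $\CR_X(G)>0$ if $G$ is virtually abelian, and $\CR_X(G)=0$ otherwise.
\end{thm}

\begin{proof}
By Proposition \ref{prop:positive} we may assume that $G$ is not virtually abelian. Fix $k\ge1$ and put $n_k=k^2(|X|^{k^2}+1)$. If $j\ge n_k$, then Proposition \ref{prop:second} gives $|C^s(j)|\le2|S(j-r)|$ for each $r=1,\dots,k^2$. These spheres are disjoint subsets of $\B(j)$, so
\[
|C^s(j)|\le\frac{2}{k^2}\,|\B(j)|.
\]
Combining this with Proposition \ref{prop:first}, for $n\ge n_k+2k$ we get
\begin{equation}\label{eq:final}
\frac{|C(n)|}{|\B(n)|}
=\frac{|C(n-2k)|}{|\B(n)|}+\sum_{j=n-2k+1}^{n}\frac{|C^s(j)|}{|\B(n)|}
\le\frac2k+2k\cdot\frac2{k^2}=\frac6k .
\end{equation}
As $k$ is arbitrary, $\CR_X(G)=0$.
\end{proof}

In particular, the conclusion of Theorem \ref{thm:stable} holds for all finite generating sets, whether or not they satisfy the growth condition. We also recover the other three cases treated in \cite{CCM19}, with no restriction on the generators.

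\begin{cor}
Non-elementary hyperbolic groups, non-abelian right-angled Artin groups and the lamplighter group $C_2\wr\Z$ have conjugacy ratio $0$ for every finite generating set. Abelian right-angled Artin groups have conjugacy ratio $1$.
\end{cor}

\begin{proof}
Groups in the first two families contain a free group of rank two, and $C_2\wr\Z$ contains an infinite torsion subgroup. Neither is possible in a finitely generated virtually abelian group. In an abelian group $|C(n)|=|\B(n)|$.
\end{proof}

\section{Reflections and further questions}

Questions 1 and 3 of \cite{CCM19} ask whether the upper limit defining $\CR_X(G)$ is always a limit, and whether its value can depend on $X$. Theorem \ref{thm:all} reduces both to virtually abelian groups, for which they are settled by \cite[Theorem 3.9]{CCM19} and its proof. So the limit always exists and is independent of $X$.

Taking $k$ as large as possible in (\ref{eq:final}) gives
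\[
\frac{|C(n)|}{|\B(n)|}=O\left(\frac1{\sqrt{\log n}}\right)
\]
for every group that is not virtually abelian, with an implied constant depending only on $|X|$. The specialised methods give better rates where they apply: $O(1/n)$ for non-elementary hyperbolic groups \cite{AC17,CCM19}, and $O((\log n)/n)$ for the groups of exponential growth and the generating sets considered in \cite{Guo25}.

\begin{qu}
How slowly can $|C(n)|/|\B(n)|$ tend to $0$?
\end{qu}

Our proof compares $C^s(n)$ with many spheres at once, so it does not decide the spherical version of the conjecture.

\begin{qu}
If $G$ is not virtually abelian, must $|C^s(n)|/|S(n)|$ tend to $0$?
\end{qu}

Finally, we never count commuting pairs, and so we do not settle the corresponding conjecture of \cite{AMV17} on the degree of commutativity.

\end{document}
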